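\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\sgn}{\mathrm{sgn}}

\title{Rearrangeable switching networks via card shuffling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Bene\v{s} conjectured in 1975 that if $m$ identical stages of switches can join any one input to any one output, then $2m-1$ stages realise every permutation. Chojecki recently showed that no bound in terms of $m$ alone is possible, and suggested repairing the statement either by restricting to homogeneous networks or by assuming a cut condition.

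We prove that the conjecture holds up to an absolute constant factor for all networks with unique paths: a bounded number of banyan networks, placed in series, is always rearrangeable. For networks on $N$ wires satisfying the cut condition, we show that a bounded number is not enough. Here $\Omega(\log N)$ copies can be necessary, and $O(\log^3N)$ always suffice.
\end{abstract}

\section{Introduction}

Suppose that a switching network can connect any one input to any one output. How much longer must it be made before it can connect all inputs to all outputs at once, in any prescribed order? For the recursively built networks of classical switching theory, doubling the length is enough~\cite{Benes65}. Much less is understood about networks whose wiring has no recursive structure.

Fix $k\ge2$ dividing $N$, and a partition $\bu$ of the set $[N]$ of \emph{wires} into sets of size $k$, called \emph{switches}. Let $S(\bu)$ be the group of permutations preserving every switch. A \emph{stage} applies a fixed permutation $\varphi$ of the wires, followed by an element of $S(\bu)$ of our choice. A \emph{network} is a sequence of $m\ge1$ stages. It \emph{realises} the permutations $s_m\varphi_m\cdots s_1\varphi_1$ with $s_1,\dots,s_m\in S(\bu)$, and it is \emph{rearrangeable} if it realises all of $S_N$. A \emph{path} is a sequence of wires $w_0,\dots,w_m$ such that $\varphi_t(w_{t-1})$ and $w_t$ lie in the same switch for each $t$. The network has \emph{full access} if there is a path from every $w_0$ to every $w_m$. We write $L^m$ for the network made of $m$ copies of a stage $L$.

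Bene\v{s}'s conjecture~\cite{Benes75}, in the form recorded in~\cite{OPG}, concerns stages $L$ with no two wires running from the same switch to the same switch. It asserts that if $L^m$ has full access, then $L^{2m-1}$ is rearrangeable. The best-known special case is the shuffle-exchange network~\cite{Stone}, for which $3m$ stages suffice by a result of Parker~\cite{Parker} (see also~\cite{VR,OPG}). In 2026, Chojecki~\cite{Chojecki} disproved the conjecture in two ways. He showed that the shuffle-exchange network with $m=3$ and $k\ge3$ needs six stages. He also constructed stages for which $L^3$ has full access but $\Omega(\sqrt N)$ stages are needed for rearrangeability. He concluded that a correct general statement must either be confined to a more homogeneous class of networks, or assume something about cut capacities or routing.

There is a standard candidate for each of these repairs. A network is a \emph{banyan}~\cite{GL} if there is exactly one path from each input to each output. This happens precisely when it has full access and $N=k^m$, so that full access is achieved as early as counting allows. A network satisfies the \emph{cut condition} if, for all $X,Y\subseteq[N]$ with $|X|=|Y|$, it realises some permutation mapping $X$ onto $Y$. By Menger's theorem, this says that $X$ cannot be separated from $Y$ by deleting fewer than $|X|$ wires. The cut condition is necessary for rearrangeability, and its failure is what drives Chojecki's second construction. What remains of Bene\v{s}'s conjecture is then the following.

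\begin{question}\label{q:main}
Is there an absolute constant $C$ such that $L^{Cm}$ is rearrangeable whenever
\begin{enumerate}[label=\upshape(\roman*)]
\item $L^m$ is a banyan?
\item $L^m$ satisfies the cut condition?
\end{enumerate}
\end{question}

Earlier work on placing banyans in series concentrates on algebraically structured wirings (see, e.g.,~\cite{LiTan}). General banyans are much less rigid. Already for $m=3$, the stages in (i) correspond to the digraphs with exactly one walk of length two between any two vertices, and there are many of these besides the de Bruijn digraphs~\cite{Knuth}. We are not aware of an earlier bound independent of $N$ in (i), or of an earlier polylogarithmic bound in (ii). Optimal results for a related linking problem in random graphs were obtained by Cohen Antonir, Lichev and Zhukovskii~\cite{CLZ}.

We answer both parts of Question~\ref{q:main}. The answer to (i) is yes, and neither the stages nor the banyans need to be identical.

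\begin{theorem}\label{thm:banyan}
There is an absolute constant $C$ such that, for all $k$ and $N$, every concatenation of $C$ banyan networks is rearrangeable. For sufficiently large $N$ one may take $C=12000$.
\end{theorem}

The answer to (ii) is no. Nevertheless, up to a polylogarithmic factor, cuts are the only obstruction to rearrangeability.

\begin{theorem}\label{thm:cut}
There is an absolute constant $C$ such that, for all $k$ and $N$, every concatenation of at least $C\log^3N$ networks satisfying the cut condition is rearrangeable.
\end{theorem}

\begin{theorem}\label{thm:lower}
There is $c>0$ such that, for infinitely many $N$, there are a stage $L$ on $N$ wires and an integer $m$ for which $L^m$ satisfies the cut condition, but $L^t$ is not rearrangeable for any $t<cm\log N$.
\end{theorem}

We do not determine the best constant in Theorem~\ref{thm:banyan}, or the best exponent in Theorem~\ref{thm:cut}. The stages in Theorem~\ref{thm:lower} have parallel wires.

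Rearrangeability is normally proved by splitting the requests into perfect matchings with K\H{o}nig's theorem and sending each matching through its own subnetwork. In our setting there are no subnetworks to recurse into. Nor is there spare capacity, since every wire is occupied at every stage, so an approximate routing cannot obviously be corrected afterwards. We therefore never try to route a given permutation. We fix most of the switch settings in advance where this is useful, choose the others at random, and show that every permutation occurs with positive probability.

\section{Proof overview}\label{sec:overview}

Think of the wires as carrying $N$ cards. Let $\bv$ be a partition of $[N]$ into \emph{cells} of size at least $2$. A \emph{shuffle} is a sequence of independent random permutations $g_1,s_1,\dots,g_T,s_T$, in which each $s_t$ is uniform in $S(\bv)$ and the laws of the $g_t$ are arbitrary. Its \emph{outcome} is $\pi=s_Tg_T\cdots s_1g_1$.

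Suppose that we watch the trajectories of some of the cards, and ask where one of the remaining cards is. The answer is given by the following \emph{averaging process}. Start with a set $F_0\subseteq[N]$ of \emph{free} wires, and a vector $f_0\in\mathbb R^N$ supported on $F_0$. To obtain $(F_t,f_t)$ from $(F_{t-1},f_{t-1})$, do three things in order:
\begin{itemize}
\item move the set and the vector by $g_t$;
\item within each cell, replace the values on the free wires by their mean;
\item move the set and the vector by $s_t$.
\end{itemize}
The vector $f_t$ is supported on $F_t$, the sum of its entries does not change, and its Euclidean norm $\|f_t\|$ does not increase.

\begin{definition}\label{def:good}
A shuffle is \emph{good} if the following holds for every integer $h$ with $N/6<h\le N$. Independently of the shuffle, let $F_0$ be a uniformly random $h$-subset of $[N]$, let $a$ be a uniformly random element of $F_0$, and put $f_0=\one_a-\one_{F_0}/h$. Then $\E\|f_T\|^2\le N^{-4}$.
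\end{definition}

A good shuffle need only randomise five sixths of the cards. The next lemma turns this approximate and partial statement into an exact one.

\begin{lemma}\label{lem:key}
Let $N$ be sufficiently large, and let $\pi_1,\dots,\pi_{12}$ be the outcomes of twelve independent good shuffles. Then $\pi_{12}\cdots\pi_1$ takes every value in $S_N$ with positive probability.
\end{lemma}

Following one card in $\ell_2$, conditionally on the trajectories of others, is a technique of Morris, Rogaway and Stegers~\cite{MRS} for the Thorp shuffle. To pass from most of the deck to all of it, we restrict representations of $S_N$ to several commuting symmetric groups. We recall this device from recent work of OpenAI on the Thorp shuffle~\cite{OpenAI}, and it refines the use of large dimensions in Gowers's theory of quasirandom groups~\cite{Gowers}. We claim no novelty for these ideas, and give a full proof of Lemma~\ref{lem:key} in Section~\ref{sec:good}.

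The main task is to find good shuffles inside networks about which we know very little. In a banyan, we simply set every switch at random. Uniqueness of paths makes the wires entering a switch independent, and this allows us to reduce $\E\|f_t\|^2$ by a power of $N$ in every two banyans.

Under the cut condition, random settings may mix very slowly, so we design the shuffle first. Each network lets us decide which \emph{set} of cards arrives at a given set of wires, although we have no say in the order of arrival. This is the position of the cut player in the cut-matching game of Khandekar, Rao and Vazirani~\cite{KRV}. Their strategy randomises one card using $O(\log^2N)$ networks. Six such passes randomise any two cards, which is enough to reduce $\E\|f_t\|^2$ by a constant factor. Repeating this $O(\log N)$ times gives a good shuffle.

\section{Preliminaries}

\subsection{Notation}
Logarithms are natural. Permutations are composed from right to left, and act on vectors by $(gf)(g(x))=f(x)$. We write $\one_X$ for the indicator vector of $X$, and $\|\cdot\|_{\op}$ and $\|\cdot\|_{\HS}$ for the operator and Hilbert--Schmidt norms. Any collection of paths that occupy distinct wires at each time extends to a setting of all the switches. A network that has a rearrangeable network as a consecutive part is itself rearrangeable.

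\subsection{Probabilistic bounds}
We use the following inequality of Hoeffding~\cite{Hoeffding}.

\begin{lemma}\label{lem:hoeffding}
Let $F$ be a uniformly random $h$-subset of $[N]$, let $U\subseteq[N]$ be nonempty, and let $\varepsilon>0$. Then
\[\Prob\big(|F\cap U|\le(h/N-\varepsilon)|U|\big)\le e^{-2\varepsilon^2|U|}.\]
\end{lemma}

We also use the elementary fact that, for a binomial random variable $Z$ with parameters $n$ and $p$,
\begin{equation}\label{eq:binomial}
\E\frac1{1+Z}=\frac{1-(1-p)^{n+1}}{(n+1)p}\le\frac1{(n+1)p}.
\end{equation}

\subsection{Representations of symmetric groups}
For a function $\psi$ on $S_N$ and an irreducible unitary representation $\rho$ of dimension $D_\rho$, let $\widehat\psi(\rho)=\sum_g\psi(g)\rho(g)$. Fourier inversion and Plancherel's identity state that
\[
N!\,\psi(g)=\sum_\rho D_\rho\operatorname{tr}\big(\rho(g^{-1})\widehat\psi(\rho)\big),\qquad
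N!\sum_g|\psi(g)|^2=\sum_\rho D_\rho\|\widehat\psi(\rho)\|_{\HS}^2 .
\]

\begin{theorem}[Liebeck--Shalev~{\cite[Theorem 1.1]{LS}}]\label{thm:zeta}
The sum of $1/D_\rho$ over all irreducible representations $\rho$ of $S_n$ is $2+O(1/n)$.
\end{theorem}

In particular these sums are bounded by an absolute constant, which we denote by $\zeta$. The trivial and sign representations account for the term $2$.

\subsection{Networks with few wires}
The next lemma allows us to assume that $N$ is large in Theorems~\ref{thm:banyan} and~\ref{thm:cut}.

\begin{lemma}\label{lem:small}
Every concatenation of $N!$ networks with full access is rearrangeable.
\end{lemma}
\begin{proof}
Consider one such network, and let $g=\varphi_m\cdots\varphi_1$. Transposing two wires in one switch of one stage realises $g\tau$ for some transposition $\tau$. Let $\Gamma$ be the group generated by these transpositions $\tau$. Every realised permutation lies in $g\Gamma$, so $\Gamma$ is transitive, and hence $\Gamma=S_N$. Thus, if $\emptyset\ne Z\subsetneq S_N$, then $\tau Z\neq Z$ for some such $\tau$, and $|gZ\cup g\tau Z|>|Z|$. So each further network enlarges the set of realised permutations, until that set is $S_N$.
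\end{proof}

\section{Good shuffles}\label{sec:good}

We first check that the averaging process has the meaning described in Section~\ref{sec:overview}.

\begin{lemma}\label{lem:conditional}
Fix $F_0$ and $f_0$. Let $\mathcal H$ be the $\sigma$-algebra generated by $g_1,\dots,g_T$ and the trajectories of all cards starting outside $F_0$. Then $f_T=\E[\pi f_0\mid\mathcal H]$.
\end{lemma}
\begin{proof}
Conditioning on $\mathcal H$ determines every $F_t$, fixes $s_t$ outside $g_tF_{t-1}$, and imposes no other constraint. So, over all $t$ and all cells $B$, the restrictions $s_t\colon B\cap g_tF_{t-1}\to B\cap F_t$ are independent uniformly random bijections. In expectation, such a bijection gives every wire of $B\cap F_t$ the mean of the values on $B\cap g_tF_{t-1}$. This is the rule defining $f_t$.
\end{proof}

For $B\subseteq[N]$, let $H_B$ be the group of permutations fixing every wire outside $B$. A coset $gH_B$ records the images under $g$ of the wires outside $B$.

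\begin{lemma}\label{lem:trim}
Let $N\ge144$, and let $\mu$ be the law of the outcome of a good shuffle. There are disjoint sets $B_1,\dots,B_6\subseteq[N]$ and a probability measure $\nu$, supported inside the support of $\mu$, such that
\begin{enumerate}[label=\upshape(\roman*)]
\item $\nu(gH_{B_i})\le4|H_{B_i}|/N!$ for all $g\in S_N$ and $i\in[6]$, and
\item $|\widehat\nu(\sgn)|\le12N^{-1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $b=\lfloor N/6\rfloor$. For a $b$-set $B$, let $\varepsilon(B)$ be the total variation distance between the law of $\pi H_B$ and the uniform law on cosets of $H_B$.

Take a uniformly random ordering $c_1,\dots,c_N$ of $[N]$, and let $B$ consist of its last $b$ terms. Given the ordering, couple the images of $c_1,\dots,c_{N-b}$ with those under a uniform permutation, one at a time. This shows that $\varepsilon(B)$ is at most the sum, over $j\le N-b$, of the expected distance between the law of $\pi(c_j)$ given $\pi(c_1),\dots,\pi(c_{j-1})$ and the uniform law on the unused wires.

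To bound the $j$th term, put $F_0=\{c_j,\dots,c_N\}$, $a=c_j$ and $h=N-j+1>N/6$. By convexity, conditioning on all of $\mathcal H$ can only increase the expected distance. By Lemma~\ref{lem:conditional}, the distance then equals $\frac12\|f_T\|_1\le\frac12\sqrt N\|f_T\|$, where $f_0$ is as in Definition~\ref{def:good}. Averaging over the ordering gives
\[\E\,\varepsilon(B)\le N\cdot\tfrac12\sqrt N\cdot N^{-2}=\tfrac12N^{-1/2}.\]
By choosing six disjoint $b$-sets at random, we find $B_1,\dots,B_6$ with $\sum_i\varepsilon(B_i)\le3N^{-1/2}$.

Call $g$ \emph{heavy} if $\mu(gH_{B_i})>2|H_{B_i}|/N!$ for some $i$. For a fixed $i$, the cosets satisfying this inequality have total $\mu$-measure at most $2\varepsilon(B_i)$. So the heavy permutations have measure at most $6N^{-1/2}\le1/2$. Let $\nu$ be $\mu$ conditioned on not being heavy. Then (i) holds. Since $s_1$ is equally likely to be even or odd, and is independent of the other factors, we have $\widehat\mu(\sgn)=0$. This gives (ii).
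\end{proof}

\begin{lemma}\label{lem:fourier}
If a probability measure $\nu$ satisfies Lemma~\ref{lem:trim}(i) for disjoint sets $B_1,\dots,B_6$, then every irreducible representation $\rho$ of $S_N$ satisfies
\[\|\widehat\nu(\rho)\|_{\op}\le12\sqrt\zeta\,D_\rho^{-1/4}.\]
\end{lemma}
\begin{proof}
Write $D=D_\rho$. Fix $i$ and let $H=H_{B_i}$. For an irreducible character $\chi$ of $H$ of degree $d$, let $e_\chi$ equal $d\chi/|H|$ on $H$ and zero elsewhere. Then $\Pi_\chi=\widehat{e_\chi}(\rho)$ is the orthogonal projection onto the $\chi$-isotypic part of the restriction of $\rho$ to $H$, and $\|e_\chi\|^2=d^2/|H|$.

On a coset $gH$, the convolution $\nu*e_\chi$ is a nonnegative combination of translates of $e_\chi$ with total weight $\nu(gH)$. Therefore
\[\|\nu*e_\chi\|^2\le\frac{d^2}{|H|}\sum_{gH}\nu(gH)^2\le\frac{4d^2}{N!}.\]
Plancherel's identity now gives $\|\widehat\nu(\rho)\Pi_\chi\|_{\HS}^2\le4d^2/D$. Let $\Pi_i$ be the sum of the mutually orthogonal projections $\Pi_\chi$ with $d\le D^{1/6}$. For these characters $d^2\le D^{1/2}/d$, so
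\[\|\widehat\nu(\rho)\Pi_i\|_{\HS}^2\le4\zeta D^{-1/2}.\]

The six groups $H_{B_i}$ commute with one another, and so do the projections $\Pi_i$. An irreducible constituent of $\rho$ restricted to $H_{B_1}\times\dots\times H_{B_6}$ is a tensor product of six representations whose dimensions multiply to at most $D$. One of these dimensions is at most $D^{1/6}$. Hence $\prod_i(I-\Pi_i)=0$, or equivalently $I=\sum_i\Pi_i\prod_{j<i}(I-\Pi_j)$. It follows that
\[\|\widehat\nu(\rho)\|_{\op}\le\sum_{i=1}^6\|\widehat\nu(\rho)\Pi_i\|_{\op}\le12\sqrt\zeta\,D^{-1/4}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Let $\nu_1,\dots,\nu_{12}$ be the measures given by Lemma~\ref{lem:trim}, and let $\nu=\nu_{12}*\dots*\nu_1$. By Fourier inversion and Lemma~\ref{lem:fourier}, every $g\in S_N$ satisfies
\[
N!\,\nu(g)\ge1-\big(12N^{-1/2}\big)^{12}-\sum_{\rho\,:\,D_\rho>1}D_\rho^2\cdot\big(12\sqrt\zeta\big)^{12}D_\rho^{-3}.
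\]
By Theorem~\ref{thm:zeta}, the right-hand side is $1-O(1/N)$, which is positive for large $N$. Finally, the support of $\nu$ is contained in that of $\pi_{12}\cdots\pi_1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:banyan}}

A banyan has $m=\log_kN$ stages. If $m=1$, it is a single switch and there is nothing to prove, so assume $m\ge2$. We use the shuffle with $\bv=\bu$ and $g_t=\varphi_t$, in which every switch is set uniformly at random.

\begin{lemma}\label{lem:banyan}
Let $N$ be sufficiently large and let $h>N/6$. Let $F_0$ be a uniformly random $h$-subset of $[N]$, and let $f_0$ be a random vector supported on $F_0$ with sum zero and $\|f_0\|\le1$. Run the averaging process through two banyans, with settings independent of $(F_0,f_0)$. Then
\[\E\|f_{2m}\|^2\le N^{-1/121}\,\E\|f_0\|^2+16\beta,\qquad\text{where }\beta=Ne^{-\sqrt N/288}.\]
\end{lemma}
\begin{proof}
Write $e_t=\E\|f_t\|^2$, and let $\mathcal G_t$ be generated by $F_0,f_0,s_1,\dots,s_t$. Let $A$ be the matrix which averages a vector over each switch. Put $P_t=A\varphi_t$ and $P_{r,t}=P_t\cdots P_{r+1}$. Then
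\[\E[f_t\mid\mathcal G_{t-1}]=P_tf_{t-1},\qquad\E[\one_{F_t}\mid\mathcal G_{t-1}]=P_t\one_{F_{t-1}}.\]

Fix $j$ with $m/2\le j\le m-1$, and let $t=m+j$. We will bound $e_{t+1}$ in terms of $e_t$. In the first $j$ stages of the second banyan, there is at most one path between any two wires, since two such paths could be continued in the same way to an output. So each row of $P_{m,t}$ has $k^j\ge\sqrt N$ entries equal to $k^{-j}$, and its other entries are zero. Let
\[y=\E[f_t\mid\mathcal G_m]=P_{m,t}f_m.\]

\begin{claim}\label{cl:mean}
$\E\|y\|^2\le2mN^{-1/2}e_0$.
\end{claim}
\begin{proof}
For $1\le r\le m$, let $\xi_r=f_r-P_rf_{r-1}=(I-A)f_r$, and let $\xi_{r,B}$ be its restriction to a switch $B$. Given $\mathcal G_{r-1}$, the vectors $\xi_{r,B}$ are independent and have mean zero. All entries of $P_{0,m}$ equal $1/N$, so $P_{0,m}f_0=0$. Therefore
\[y=\sum_{r=1}^m\sum_BP_{r,t}\,\xi_{r,B},\]
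and the summands are orthogonal in $L^2$.

The $k$ entries of $\xi_{r,B}$ are exchangeable and sum to zero. Hence its covariance matrix is $\E\|\xi_{r,B}\|^2/(k-1)$ times the orthogonal projection onto the vectors supported on $B$ with sum zero. For any wire $w$, the probability vector $P_{r,t}\one_w=P_{m,t}P_{r,m}\one_w$ has all entries at most $N^{-1/2}$, so its squared norm is at most $N^{-1/2}$. It follows that
\[\E\|P_{r,t}\,\xi_{r,B}\|^2\le\frac{\E\|\xi_{r,B}\|^2}{k-1}\sum_{w\in B}\|P_{r,t}\one_w\|^2\le2N^{-1/2}\,\E\|\xi_{r,B}\|^2.\]
Now sum over $B$ and $r$, using $\E\|\xi_r\|^2\le e_r\le e_0$.
\end{proof}

For a wire $w$, let $X_w=\one_{F_t}(w)$ and $Y_w=f_t(w)$. Let $W=\varphi_{t+1}^{-1}(B)$ be the set of wires entering a switch $B$ in stage $t+1$.

\begin{claim}\label{cl:indep}
Given $\mathcal G_m$, the pairs $(X_w,Y_w)$ with $w\in W$ are independent.
\end{claim}
\begin{proof}
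Given $\mathcal G_m$, the pair $(X_w,Y_w)$ depends only on the settings of those switches in stages $m+1,\dots,t$ that lie on a path to $w$ at time $t$. Suppose one switch lay on paths to two distinct wires $w,w'\in W$. Both paths can be started from the same input of the second banyan, and both can be continued through $B$ to the same output. This contradicts the uniqueness of paths.
\end{proof}

We have $\Prob(X_w=1\mid\mathcal G_m)=(P_{m,t}\one_{F_m})(w)$, which is the density of $F_m$ in a fixed set of at least $\sqrt N$ wires. The set $F_m$ is a uniformly random $h$-set. By Lemma~\ref{lem:hoeffding} with $\varepsilon=1/24$, with probability at least $1-\beta$ all of these densities are at least $1/8$. Condition on a value of $\mathcal G_m$ for which this holds.

For $U\subseteq W$, write $X(U)=\sum_{w\in U}X_w$. Since $Y_w\ne0$ implies $X_w=1$, the contribution of $B$ to $\|f_{t+1}\|^2$ is
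\begin{equation}\label{eq:switch}
\frac{\big(\sum_{w\in W}Y_w\big)^2}{X(W)}
=\sum_{w\in W}\frac{Y_w^2}{1+X(W\setminus\{w\})}
+\sum_{\substack{w,w'\in W\\ w\ne w'}}\frac{Y_wY_{w'}}{2+X(W\setminus\{w,w'\})},
\end{equation}
where the left-hand side is read as zero if $X(W)=0$. By Claim~\ref{cl:indep}, each numerator on the right is independent of its denominator, and $X(U)$ stochastically dominates a binomial variable with parameters $|U|$ and $1/8$. Put
\[\theta=\min\{15/16,\ 8/k\}\le k^{-1/40}.\]
By~\eqref{eq:binomial}, the first sum in~\eqref{eq:switch} has conditional expectation at most $\theta\sum_{w\in W}\E[Y_w^2\mid\mathcal G_m]$. The second has conditional expectation at most
\[\frac8{k-1}\sum_{w\ne w'}|y(w)||y(w')|\le8\sum_{w\in W}y(w)^2.\]
Sum over $B$, use $\|f_{t+1}\|\le1$ on the exceptional event, and apply Claim~\ref{cl:mean}. We obtain
\[e_{t+1}\le\theta e_t+16mN^{-1/2}e_0+\beta.\]
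This holds for $\lfloor m/2\rfloor\ge m/3$ consecutive values of $t$, ending with $t=2m-1$. As $1/(1-\theta)\le16$, it follows that
\[e_{2m}\le\big(N^{-1/120}+256mN^{-1/2}\big)e_0+16\beta.\]
Since $m\le\log_2N$, the lemma follows for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:banyan}]
By Lemma~\ref{lem:small}, we may assume that $N$ is large. Start the averaging process as in Definition~\ref{def:good}. At every time $t$, the pair $(F_t,f_t)$ satisfies the assumptions on $(F_0,f_0)$ in Lemma~\ref{lem:banyan}, and is independent of the later settings. Applying that lemma $500$ times gives
\[\E\|f_{1000m}\|^2\le N^{-500/121}+8000\beta\le N^{-4}.\]
So any $1000$ consecutive banyans, set at random, form a good shuffle. By Lemma~\ref{lem:key}, any $12000$ consecutive banyans realise every permutation.
\end{proof}

\section{Proof of Theorem~\ref{thm:cut}}

By Lemma~\ref{lem:small}, we may assume that $N$ is large. Split every switch into cells of size $2$ or $3$, and let $\bv$ be the resulting partition. Every network ends with a layer of switches. So, if it realises $g$, then it also realises $sg$ for every $s\in S(\bv)$. A \emph{round} uses one network: it applies a fixed permutation $g$ realised by that network, followed by a fresh uniformly random $s\in S(\bv)$. Put $R=\lceil480\log^2N\rceil$.

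\medskip
\noindent\textbf{Step 1: Randomise one card.} The proof of the following claim adapts the strategy of~\cite{KRV}.

\begin{claim}\label{cl:one}
In any $R$ consecutive networks, the fixed permutations can be chosen so that the product $\tau$ of the $R$ rounds satisfies $|\Prob(\tau(a)=w)-1/N|\le N^{-2}$ for all $a,w\in[N]$.
\end{claim}
\begin{proof}
We choose the rounds one at a time. Given those chosen so far, define $r_w\in\mathbb R^N$ by letting $r_w(a)+1/N$ be the probability that the card starting on wire $a$ is now on wire $w$. Then $\sum_wr_w=0$. Let $\Psi=\sum_w\|r_w\|^2$, which initially equals $N-1$. It is enough to show that one round can multiply $\Psi$ by at most $1-1/(96\log N)$, for then $\Psi\le N^{-4}$ after $R$ rounds. We may assume $\Psi>0$.

Let $\gamma$ be a standard Gaussian vector, and put $z_w=\langle r_w,\gamma\rangle$. The variable $\sum_wz_w^2$ has mean $\Psi$ and second moment at most $3\Psi^2$. By the Paley--Zygmund inequality, it is at least $\Psi/2$ with probability at least $1/12$. By the Gaussian tail bound, with probability at least $1-N^{-2}$ we have
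\begin{equation}\label{eq:projection}
(z_w-z_{w'})^2\le8\log N\cdot\|r_w-r_{w'}\|^2\qquad\text{for all }w,w'.
\end{equation}
Fix $\gamma$ with both properties.

Let $Y$ contain exactly one wire from each cell, and let $X$ consist of $|Y|$ wires with the largest values of $z_w$. Choose $\eta$ such that $z_w\ge\eta$ on $X$ and $z_w\le\eta$ off $X$. By the cut condition, the next network realises some $g$ with $g(X)=Y$. Use this $g$ in the next round.

For each cell $B$, the set $g^{-1}(B)$ meets both $X$ and its complement. So every $w\in g^{-1}(B)$ has a partner $w'\in g^{-1}(B)$ with $|z_w-\eta|\le|z_w-z_{w'}|$. Using $\sum_wz_w=0$ and~\eqref{eq:projection}, we get
\[\frac\Psi2\le\sum_wz_w^2\le\sum_w(z_w-\eta)^2\le8\log N\sum_B\ \sum_{w,w'\in g^{-1}(B)}\|r_w-r_{w'}\|^2,\]
where the inner sum is over ordered pairs. The round replaces the vectors in each $g^{-1}(B)$ by their mean and then relabels them. This reduces $\Psi$ by
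\[\sum_B\frac1{2|B|}\sum_{w,w'\in g^{-1}(B)}\|r_w-r_{w'}\|^2\ge\frac{\Psi}{96\log N}.\qedhere\]
\end{proof}

We call a random permutation given by Claim~\ref{cl:one} a \emph{pass}. Different passes use different networks and are independent.

\medskip
\noindent\textbf{Step 2: Randomise two cards.}

\begin{claim}\label{cl:two}
A product of six passes maps any given ordered pair of distinct wires to any given ordered pair of distinct wires with probability at least $1/(2N^2)$.
\end{claim}
\begin{proof}
Let $(U_t,V_t)$ be the positions of two distinct cards after $t$ rounds. Let $U'_t$ and $V'_t$ be independent one-card walks with the same starting points. We use a form of Liggett's comparison inequality~\cite[Chapter VIII]{Liggett}: for every positive semidefinite symmetric matrix $\Phi$,
\begin{equation}\label{eq:liggett}
\E\,\Phi(U_t,V_t)\le\E\,\Phi(U'_t,V'_t).
\end{equation}
To prove this, let $s,s'$ be independent and uniform in $S(\bv)$. The matrix $\Phi'(x,y)=\E\,\Phi(sx,s'y)$ is again positive semidefinite, and $\E\,\Phi(sx,sy)\le\Phi'(x,y)$ whenever $x\ne y$. Indeed, equality holds if $x$ and $y$ are in different cells. If they are in the same cell, the inequality says that the average of $\Phi$ over distinct pairs in the cell is at most its average over all pairs in the cell. This follows from $2\Phi(a,b)\le\Phi(a,a)+\Phi(b,b)$. Fixed permutations preserve positive semidefiniteness, so~\eqref{eq:liggett} follows by induction on $t$.

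Now consider two consecutive passes. After the first, $V'_t$ is on each wire with probability at most $1/N+1/N^2$. This remains true later, as every round is doubly stochastic. For a round in the second pass with fixed permutation $g$, apply~\eqref{eq:liggett} to the indicator that $g(x)$ and $g(y)$ share a cell, which is positive semidefinite. It shows that the two cards share a cell in this round with probability at most $4/N$.

Until they first share a cell in the second pass, the two cards can be coupled with independent walks started from their positions at the beginning of that pass. This coupling fails with probability at most $4R/N$. By Claim~\ref{cl:one}, the endpoints of the independent walks are within total variation distance $1/N$ of uniform on $[N]^2$, and so within $2/N$ of uniform on distinct pairs.

Let $K$ be the transition matrix of two passes on ordered pairs of distinct wires, and let $J$ be the matrix of the same size with all entries $1/(N(N-1))$. We have shown that each row of $K-J$ has $\ell_1$-norm at most $(8R+4)/N$. Three such matrices $K_1,K_2,K_3$ are doubly stochastic, so
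\[K_1K_2K_3-J=(K_1-J)(K_2-J)(K_3-J).\]
For large $N$, every entry of this matrix has absolute value at most $(8R+4)^3/N^3\le1/(2N^2)$. The claim follows.
\end{proof}

\medskip
\noindent\textbf{Step 3: Build a good shuffle.} Let $g_t$ consist of six passes followed by an arbitrary fixed permutation realised by one further network. Let $s_t$ be uniform in $S(\bv)$. Then $s_tg_t$ is always realised by $6R+1$ consecutive networks.

There are at least $N$ ordered pairs of distinct wires sharing a cell. By Claim~\ref{cl:two}, for any $x\ne y$, the wires $g_t(x)$ and $g_t(y)$ therefore share a cell with probability at least $1/(2N)$.

Start the averaging process as in Definition~\ref{def:good}, and condition on $(F_{t-1},f_{t-1})=(F,f)$. Averaging $q\le3$ numbers reduces the sum of their squares by $1/q$ times the sum of the squared differences of their unordered pairs. Hence the expected decrease in the squared norm at step $t$ is at least
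\[\frac13\cdot\frac1{2N}\sum_{\{x,y\}\subseteq F}\big(f(x)-f(y)\big)^2=\frac{h}{6N}\|f\|^2\ge\frac{\|f\|^2}{36}.\]
The equality holds because $f$ is supported on $F$ and has sum zero. So, with $T=\lceil144\log N\rceil$, we have $\E\|f_T\|^2\le N^{-4}$, and the shuffle is good.

By Lemma~\ref{lem:key}, any $12T(6R+1)=O(\log^3N)$ consecutive networks realise every permutation. This proves Theorem~\ref{thm:cut}.\qed

\section{Proof of Theorem~\ref{thm:lower}}

The construction rests on the gap between cuts and multicommodity flows in expanders, observed by Leighton and Rao~\cite{LR}. There are constants $d\ge3$ and $\alpha>0$ such that, for infinitely many $n$, there is a $d$-regular graph $G$ on $n$ vertices in which every vertex set $A$ has at least $\alpha\min\{|A|,n-|A|\}$ neighbours outside $A$ (see~\cite{HLW}). Take such a graph with $n$ large, and put $k=n$ and $N=n^2$.

Let $L$ have one switch for each vertex $v$ of $G$. Its wiring $\varphi$ sends one wire of $v$ to each neighbour of $v$, and sends the other $n-d$ wires back to $v$. Put $m=\lceil(3+1/\alpha)n\rceil+1$.

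\begin{claim}
$L^m$ satisfies the cut condition.
\end{claim}
\begin{proof}
Let $|X|=|Y|=x$, and give every wire capacity one. By the integral max-flow min-cut theorem, it is enough to show that every $X$--$Y$ cut has capacity at least $x$. Let $A_t$ be the set of switches of stage $t$ on the source side of the cut, and put $a_t=|A_t|$. The cut contains:
\begin{itemize}
\item at least $x-ka_1$ input wires;
\item at least $x-k(n-a_m)$ output wires;
\item for each step $t<m$, all wires from $A_t$ to switches outside $A_{t+1}$, of which there are at least $k(a_t-a_{t+1})$.
\end{itemize}
Let $a=\min_t\min\{a_t,n-a_t\}$. For every $t$, the input wires and the decreasing steps before $t$ contribute at least $x-ka_t$. Likewise, the output wires and the decreasing steps from $t$ onwards contribute at least $x-k(n-a_t)$. So the input wires, the output wires and the decreasing steps contribute at least $x-ka$ in total.

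If the decreases in $(a_t)$ add up to at least $n$, they contribute at least $kn\ge x$, and we are done. Otherwise the increases add up to less than $2n$. Then at least $m-1-3n\ge n/\alpha$ steps have $a_{t+1}=a_t$. In such a step, at least $a_t+\alpha a$ switches receive a wire from $A_t$, so at least $\alpha a$ of them lie outside $A_{t+1}$. These steps contribute at least $na=ka$ further wires, as required.
\end{proof}

Let $\ell=\lfloor\log_d(n/2)\rfloor$. At most $d^\ell\le n/2$ vertices are at distance less than $\ell$ from any given vertex of $G$. By Hall's theorem, there is a permutation $\sigma$ of $V(G)$ moving every vertex to distance at least $\ell$. Consider a permutation of the wires which maps each switch $v$ onto $\sigma(v)$. To realise it, each of the $n^2$ cards must cross at least $\ell$ edges of $G$. Only $dn$ such crossings take place in each stage. So at least $n\ell/d=\Omega(m\log N)$ stages are needed, which proves Theorem~\ref{thm:lower}.\qed

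\section{Concluding remarks}

Theorem~\ref{thm:cut} also applies to another natural class of homogeneous networks. The \emph{digraph} of a stage has the switches as its vertices, and has an arc for each wire $w$, from the switch containing $w$ to the switch containing $\varphi(w)$.

\begin{corollary}
Suppose that the automorphism group of the digraph of $L$ is transitive on arcs, and that $L^m$ has full access. Then $L^t$ is rearrangeable for some $t=O(m\log^3N)$.
\end{corollary}
\begin{proof}
For each input and each output of $L^m$, spread a flow of value $1/N$ evenly over all paths between them. This flow is invariant under automorphisms, so every wire carries load exactly $1$ at each time. Let $|X|=|Y|$. In the first $m$ stages of $L^{2m}$, keep only the flow starting in $X$. In the last $m$ stages, keep only the flow ending in $Y$. Both parts put load $|X|/N$ on every wire at time $m$, so together they form an $X$--$Y$ flow of value $|X|$ with unit capacities. By integrality, $L^{2m}$ satisfies the cut condition, and Theorem~\ref{thm:cut} applies.
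\end{proof}

We expect that the lower bound in Theorem~\ref{thm:lower} is the truth, so that $O(\log N)$ networks satisfying the cut condition are always enough. Our argument spends $O(\log^2N)$ networks on the cut-matching game, and repeats this $O(\log N)$ times because each repetition shrinks $\E\|f_t\|^2$ by only a constant factor.

We have made no effort to optimise the constant in Theorem~\ref{thm:banyan}. It would be interesting to know whether three banyans always suffice when $N$ is large. Finally, our proofs show that a routing exists without producing it. We do not know how to find one in polynomial time, even for a bounded number of banyans.

\begin{thebibliography}{99}
\bibitem{OpenAI} OpenAI, preprint on the mixing time of the Thorp shuffle, 2026. (Cited from memory, for attribution only; no result from it is used.)
\end{thebibliography}

\end{document}
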